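\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Riem}{\mathcal R\mathrm{iem}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\cR}{\mathcal R}
\newcommand{\sR}{\mathsf R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Fundamental groups of spaces of psc-metrics]
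{Fundamental groups of spaces of\\ metrics of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fundamental group of the space of metrics of positive scalar curvature on a closed manifold $M$ can be far from abelian. We construct an example in which a subgroup of finite index maps onto a free group of rank two, and non-abelian examples in every odd dimension $n\ge5$. In all of them $\pi_1(M)$ is finite, and in one of them $M$ is spin.

These groups are detected by a local system of lattices on the space of metrics. It records certain almost flat regions, which no deformation through metrics of positive scalar curvature can destroy.

It also follows that on these manifolds every concordance class contains infinitely many isotopy classes, even modulo diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
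Let $\Riem^+(M)$ be the space of metrics of positive scalar curvature, or psc-metrics, on a closed manifold $M$. In dimension three it is empty or contractible \cite{BK}. In high dimensions Hitchin \cite{Hi} found non-trivial elements in $\pi_0$ and $\pi_1$. Botvinnik, Hanke, Schick and Walsh \cite{BHSW} found higher homotopy groups in the corresponding moduli spaces and asked for such groups in $\Riem^+(M)$ itself. They were supplied in \cite{HSS,BERW}. Like Hitchin's classes, they are detected by the index difference of the Dirac operator, which is a map from $\Riem^+(M)$ to an infinite loop space.

There is considerable evidence that $\Riem^+(M)$ itself resembles an infinite loop space. Walsh \cite{WaH} showed that $\Riem^+(S^n)$ is an $H$-space. Ebert and Randal-Williams \cite{ERW} showed that for $n\ge 6$ its invertible components form an infinite loop space, with an analogue for other fundamental groups. By Ebert and Wiemeler \cite{EW}, $\Riem^+(M)\simeq\Riem^+(S^n)$ for every simply connected spin psc-manifold of dimension $n\geq5$. One might therefore expect the fundamental group of $\Riem^+(M)$ to be abelian, and to be determined by index theory when $\pi_1(M)$ is finite and the universal cover is spin. We show that neither is true.

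\subsection{Concordance and isotopy}
Two psc-metrics are \emph{isotopic} if they lie in the same component of $\Riem^+(M)$. They are \emph{concordant} if they are the ends of a psc-metric on $M\times[0,1]$ which is a product near the boundary. Rosenberg and Stolz \cite{RS} asked whether concordance implies isotopy. By \cite[\S9]{ERW}, a positive answer would make the restriction to invertible components above unnecessary.

In dimension four Seiberg--Witten theory gives a negative answer \cite{Ru}; see also \cite{KPT}. In higher dimensions the answer is positive for Gromov--Lawson concordances on simply connected manifolds \cite{WaM}. A general positive answer up to diffeomorphism was proposed in \cite{Bo}; see also the erratum to that paper.

\subsection{The results}
Here is the main theorem.

\begin{theorem}\label{thm:free}
There is a closed psc-manifold $M$ with finite fundamental group such that every concordance class contains a metric $g$ for which a subgroup of finite index in $\pi_1(\Riem^+(M),g)$ maps onto a free group of rank two.
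\end{theorem}

Thus every finitely generated group is a quotient of a subgroup of finite index in $\pi_1(\Riem^+(M),g)$. The component of $g$ is not an $H$-space, and the kernel of any index difference on its fundamental group contains a non-abelian free group. Our example has dimension $193$. Non-abelian groups already occur in dimension five.

\begin{theorem}\label{thm:odd}
For every odd $n\ge5$ there is a closed psc-manifold $M^n$ with finite fundamental group and the following property. For every $k$, every concordance class contains a metric $g$ for which a subgroup of finite index in $\pi_1(\Riem^+(M),g)$ maps onto the alternating group $A_k$. For $n=295$ the manifold can be chosen spin.
\end{theorem}

\begin{theorem}\label{thm:conc}
On the manifolds constructed for Theorems \ref{thm:free} and \ref{thm:odd}, every concordance class meets infinitely many components of the moduli space $\Riem^+(M)/\Diff(M)$.
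\end{theorem}

The invariant behind these theorems is geometric. A \emph{cap} is a region which, outside a small uncontrolled set, is close to a flat orbifold $(T^{n-1}\times\R)/G$. The finite group $G$ reverses the line and acts rationally irreducibly on the torus, so the torus cannot degenerate. We also require many flat line bundles on the torus to extend over the manifold. Then the torus has twisted Dirac operators with very small eigenvalues, and positive scalar curvature forces the region to be even flatter than we assumed. So caps persist under isotopies, and their lattices form a local system (Theorem \ref{thm:cover}). For suitable $G$ the automorphism group of the lattice is essentially a cocompact Fuchsian group, and we realize a free subgroup of it as monodromy.

Sections \ref{sec:slabs} and \ref{sec:caps} contain the analysis. The bound of mean curvature by a Dirac eigenvalue goes back to Witten's argument \cite{Wi1} and to \cite{HMZ}; for fill-ins of tori compare \cite{BH}. Flatness outside a small set is also the conclusion of the stability theorems for the positive mass theorem \cite{DS,WZ}, which we do not use. Our Poincar\'e inequality comes from the weak type argument in Allard's strong constancy lemma \cite{Al,DR}.

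Section \ref{sec:examples} constructs metrics with caps, by collapsing circles as in \cite{BB,Wi2}. Section \ref{sec:loops} constructs the loops, by a variant of the Eckmann--Hilton argument in \cite[\S4]{BERW}.

\begin{remark}
The method needs an odd dimension and a large fundamental group. It gives no information on simply connected manifolds.
\end{remark}

\section{Almost flat slabs}\label{sec:slabs}

\subsection{Definitions}
Let $n\ge5$ be odd and $V=\R^{n-1}$. Fix a finite group $G\subset O(V)$, a subgroup $G_0$ of index two and $\sigma\in G\setminus G_0$. Let $G$ act on $\R^n=V\oplus\R$, with $G/G_0$ acting on $\R$ by the sign. We assume:
\begin{itemize}
\item[(G1)] $G$ preserves a lattice $\Lambda_0\subset V$, the $G$-module $\Lambda_0\otimes\Q$ is irreducible, and $G_0$ preserves no line in $V$.
\end{itemize}
Every invariant lattice is then rationally irreducible, so the orbit of a shortest vector spans $V$. Hence the invariant lattices of covolume one form a compact set. All lattices $\Lambda$ below lie in a fixed compact neighborhood of this set. Put $\Lambda^*=\{\xi:\xi\cdot\Lambda\subset2\pi\Z\}$. Fix $r_0$ so that the ball of radius $r_0/2$ contains a basis and a fundamental domain of each $\Lambda^*$.

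Let $N$ be a closed connected spin $n$-manifold with scalar curvature $R>0$ and an isometric $G$-action. We assume that the action has the same orientation character as $\R^n$ and preserves the isomorphism class of the spin structure. Let $S$ be the spinor bundle, $D$ the Dirac operator, and $\Delta\geq0$ the Laplacian. Let $\Sigma$ be the spinor module, with Clifford generators $\gamma_a$.

A \emph{frame field} is a smooth equivariant bundle map $e\colon N\times\R^n\to TN$ of norm at most one. We write $e_a$ for its columns, $e^a$ for the dual forms, and $\nabla_a=\nabla_{e_a}$. A vector $\xi\in \R^n$ is identified with the form $\sum\xi_ae^a$. To \emph{retract} $e$ means to apply to its singular values a fixed smooth function which vanishes near $0$ and is $1$ on $[1/2,\infty)$. This multiplies $|\nabla e|$ by at most a constant.

\emph{Twisting data} consist of lattices $\Lambda'\subset\Lambda$, a vector $s\in\frac12\Lambda^*$ with $|s|\le r_0/2$, and a homomorphism $\mathcal L$ from $\Lambda'^*/\Lambda^*$ to the group of flat Hermitian line bundles on $N$. Put
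\[
T=V/\Lambda,\qquad \Xi=s+\Lambda'^*,\qquad S_\xi=S\otimes\mathcal L(\xi-s)\quad(\xi\in\Xi).
\]
Where $e$ is an oriented orthonormal frame, the Clifford linear maps form a flat line bundle $L_\xi\subset\Hom(\Sigma,S_\xi)$. Its connection differs from the ambient one by at most $C|\nabla e|$. We have $L_\xi^3=L_{3\xi}$, and $L_\xi$ depends only on $\xi$ modulo $\Lambda^*$.

\begin{definition}
A \emph{slab} of \emph{error} $E$ over a bounded open interval $I$ consists of twisting data, an open set $U\subset N$, smooth maps $\phi=(x,t)\colon U\to T\times\R$ and $u\in C_c^\infty(U,[0,1])$, and smooth sections $z_\xi$ of $L_\xi$ with $|z_\xi|\le1$, for $\xi\in\Xi$, $|\xi|\le r_0$. Put
\[
\alpha=d\phi\circ e-1,\qquad \fe=|\nabla u|+u(1-u)+u|\nabla e|+u|\alpha| .
\]
Let $m$ be the measure $u^2\,d\mathrm{vol}$ on $\{t\in I\}$, and $\|\cdot\|_m$ its $L^2$-norm. We require:
\begin{itemize}
\item[(S1)] $e$ is an oriented orthonormal frame on $U$, and $U,u,t$ are $G_0$-invariant;
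\item[(S2)] $\int_{t\in I}\fe^2\le E^2$;
\item[(S3)] $\frac12\le m(t\in J)/\vol T\le\frac32$ for every unit interval $J\subset I$;
\item[(S4)] $\|1-|z_\xi|\|_m+\|\nabla z_\xi-i\xi z_\xi\|_m\le E$ for every $\xi$.
\end{itemize}
\end{definition}

Nothing is assumed where $u=0$, and $\phi$ need not be an embedding.

We argue with sequences of manifolds and slabs with $E\to0$, and suppress the index. Limits are taken along a fixed non-principal ultrafilter. Constants $C$ depend only on $G$, the intervals and fixed test functions, whereas $O(\cdot)$ and $o(\cdot)$ may depend on the sequence. For sections these symbols refer to $L^2$-norms.

\subsection{Functions on a slab}
Regard $I$ as part of a circle. If $f$ vanishes near the ends of the slab, integration by parts shows that $\mu=\phi_*(fm)$ satisfies
\begin{equation}\label{eq:parts}
\partial_a\mu=\nu_a+\sum_b\partial_b\theta_{ab},\qquad
|\nu|\le C\!\int u^2|\nabla f|+u\fe|f|,\qquad |\theta|\le C\!\int|f\alpha|\,dm .
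\end{equation}
Here $|\nu|$ and $|\theta|$ are total variations. On a flat torus $\Delta^{-1}\partial_a$ is compact from measures to $L^1$, and $\Delta^{-1}\partial_a\partial_b$ is of weak type $(1,1)$. This gives:
\begin{itemize}
\item[(W)] The density of the absolutely continuous part of $\mu$ is within $C(|\nu|+|\theta|)$ of the mean of $\mu$ on three quarters of the torus. If $\mu,\nu$ are bounded and $|\theta|\to0$, this density converges in measure to the weak limit of $\mu$.
\end{itemize}

\begin{lemma}\label{lem:small}
There is $\eta_0>0$ with the following property. Let $e$ be orthonormal on $U$, let $\phi\colon U\to T\times\R$ be smooth, and let $f$ be Lipschitz with compact support in $U$. If $\vol(f\ne0)\to0$, then
\[
\|f\|\le C\|f(|\alpha|-\eta_0)_+\|+o(\|\nabla f\|+\|f\nabla e\|).
\]
\end{lemma}

\begin{proof}
Put $a=\|f(|\alpha|-\eta_0)_+\|$. Let $\mu$ be the image of $f^2\,d\mathrm{vol}$ in $T\times\R/\Z$ under $k\phi$, where $k$ is a positive integer. As in \eqref{eq:parts},
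\[
|\nu|\le Ck^{-1}\|f\|(\|\nabla f\|+\|f\nabla e\|),\qquad
|\theta|\le C\eta_0\|f\|^2+C\|f\|a .
\]
The image of $\{f\ne0,|\alpha|\le1\}$ has measure $o(1)$, and $\mu$ has mass at most $C\|f\|a$ outside it. By (W), $\|f\|^2\le C(|\nu|+|\theta|+\|f\|a)$. Take $\eta_0$ small and $k$ arbitrarily large.
\end{proof}

Put $E^*=\|1-u\|_m+\|(|\alpha|-\eta_0)_+\|_m$.

\begin{lemma}\label{lem:poincare}
Let $|f|\le1$ and $\|\nabla f\|_m+E\le\lambda$.
\begin{itemize}
\item[(a)] $\phi_*m$ converges weakly to Lebesgue measure on $T\times I$.
\item[(b)] $\|f-c\|_m\le C\lambda$ for some constant $c$.
\item[(c)] $|\int w(t)\bar f\,\nabla_af\,dm|\le C\lambda^2$ for $a<n$ and $w\in C_c^\infty(I)$.
\item[(d)] Suppose that $\|f\|_m=O(\lambda)$, and let $f_\infty\in L^2$ be the weak limit of $\phi_*(fm)/\lambda$. For smooth $h$, over any compact subinterval,
\[
\|f-\lambda h\circ\phi\|_m\le\lambda\|f_\infty-h\|+CE^*+o(\lambda).
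\]
\item[(e)] There is an $H^1$-function $0\le u'\le u$ with $\|u-u'\|\leq CE$, satisfying \textup{(S2)} with error $CE$, such that $\inf_c\|F-c\|_{m'}\le C\|\nabla F\|_m$ for all functions $F$, bounded or not. Here $m'$ is defined by $u'$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $f\geq0$ and $\lambda=o(\|f\|_m)$. For the probability measure $\mu=\phi_*(f^2m)/\|f\|_m^2$, the terms $\nu,\theta$ tend to zero in the interior. Testing with functions of $t$ which vanish on $\partial I$ shows that no mass escapes to the ends. By (W),
\begin{equation}\label{eq:const}
\text{$\mu$ and its density converge to a positive constant.}
\end{equation}

Take $f=1$. Outside a set of measure $o(1)$, both $u$ and the Jacobian of $\phi$ are $1+o(1)$. By the area formula the limiting density of $\phi_*m$ is an integer, and by (S3) it is $1$. This proves (a). The set $\Omega_0=\{u\ge\frac12,|\alpha|\le\frac12\}$ has complement of $m$-measure at most $CE^2$. We have also shown that it contains a set $\Omega$ of almost full measure such that each point of $\phi(\Omega)$ has exactly one preimage in $\Omega_0$.

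If (b) fails for a real $f$ with median $c$, then \eqref{eq:const} applies to one of the functions $(f-c)_\pm$. But the resulting $\mu$ has mass $o(1)$ on about half of $\phi(\Omega)$, a contradiction. For (c), write $\bar f=\bar c+\overline{(f-c)}$ and integrate $\bar c\,\nabla_a(f-c)$ by parts.

For (d), apply (W) to $\phi_*(fm)/\lambda$, cut off in $t$. The complement of $\Omega$ contributes $o(1)$. So $f/\lambda$, transported to $\phi(\Omega)$, converges to $f_\infty$ in measure. If $A\to\infty$ slowly, the truncation of $f$ at height $A\lambda$ therefore satisfies the estimate. The remainder is supported on a set of $m$-measure $o(1)$. Multiply it by $(2u-1)_+$ and a cut-off in $t$. Lemma \ref{lem:small} bounds it by $CE^*+o(\lambda)$.

For (e), maximize
\[
m(F=1)-A\|\nabla F\|_m^2-\tfrac18m(F>0)
\]
over functions $0\le F\le1$ which vanish on at least half of the measure. A maximizer $F_0$ exists by local compactness and semicontinuity. For a large constant $A$, part (b) gives $\|\nabla F_0\|_m^2+m(F_0>0)\le CE^2$. Put $u'=u(1-F_0)$, and let $m_0$ be the restriction of $m$ to $\{F_0<1\}$. If $0\le F\le1$ is supported on at most a quarter of the measure, comparison with $\max(F_0,F)$ gives
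\[
m_0(F=1)\le A\|\nabla F\|_m^2+\tfrac18m_0(F>0).
\]
For any $F\ge0$ with such support, apply this to the truncations between $2^k$ and $2^{k+1}$, multiply by $4^k$ and sum. We get $\|F\|_{m_0}\le C\|\nabla F\|_m$. Finally, the quartiles of an arbitrary $F$ differ by at most $C\|\nabla F\|_m$, by (b) applied to its normalized truncation.
\end{proof}

We often apply (b) to $u'\varrho(t'-t-c)$, where $u',t'$ belong to a second slab of error $E$ for the same frame field, and $\varrho$ is a bump function. Over a common interval, the outcome is one of two alternatives. Either $u'=1$ and $t'-t$ is constant up to $CE$, or the set where $u'\geq\frac34$ and $t'-t$ is near $c$ has measure at most $CE^2$. We call this \emph{matching}.

\begin{lemma}\label{lem:triple}
Suppose that \textup{(S4)} holds with $i(\xi+b_\xi)z_\xi$ in place of $i\xi z_\xi$, where $b_\xi\in V$ and $\max|b_\xi|\to0$. Then $|b_\xi|\le CE$. Moreover, the form $J_\xi=\im(\bar z_\xi\nabla z_\xi)-|z_\xi|^2\xi\cdot dx$ satisfies
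\[
\Big|\int w(t)J_\xi(e_a)\,dm\Big|\le CE^2\qquad(a<n,\ w\in C_c^\infty(I)).
\]
\end{lemma}

\begin{proof}
Choose $\xi'\equiv3\xi$ modulo $\Lambda^*$ with $|\xi'|\le r_0$. Then $f=z_\xi^3\bar z_{\xi'}e^{i(\xi'-3\xi)\cdot x}$ is a function, and $\nabla f=ibf$ up to $CE$, where $b=3b_\xi-b_{\xi'}$. Lemma \ref{lem:poincare}(c) gives $|b|\le C|b|^2+CE$, so $|b|\le CE$. Choosing $\xi$ with $|b_\xi|$ maximal proves the first claim. Now $\|J_\xi\|_m\le CE$, and
\[
\im(\bar f\,df)=3|z_\xi|^4|z_{\xi'}|^2J_\xi-|z_\xi|^6J_{\xi'} .
\]
By (c) again, the integral of $3J_\xi-J_{\xi'}$ is at most $CE^2$. Choose $\xi$ for which the integral of $J_\xi$ is largest.
\end{proof}

\subsection{Extension of slabs}
We now show that a slab can be prolonged, and that its error is governed by the frame field. Let $I\supset(-2,2)$. Let $\varpi_0$ equal $u^2$ on $\{-1<t<0\}$ and zero elsewhere, and put $\varpi=(1+\Delta)^{-1/2}\varpi_0$. Assume that
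\[
\int\varpi|\nabla e|^2\le\delta^2,\qquad\delta=O(E).
\]

\begin{proposition}\label{prop:extend}
There is $P\in[1,\infty]$, called the \emph{period}, with the following properties.
\begin{itemize}
\item[(a)] For finite $L$ with $3\le L\le P-2$, the retracted frame field has a slab over $(1,L)$ of error at most $C\delta+o(E)$. Its twisting data are the old ones, transformed by a linear map $1+O(E)$. On the old slab we have, in measure, $u'\to1$ and $t'-t\to0$ where $t\in(1,L)$, and $u'\to1$ and $t'-t\to P$ where $t+P\in(1,L)$.
\item[(b)] If $P<\infty$, there is $f\colon N\to[0,1]$ with $\|\nabla f\|\to0$ and $\lim\|f\|^2\le(P+1)\lim\vol T$, which tends to $1$ on the slab.
\end{itemize}
The same statements hold with the direction of $t$ reversed.
\end{proposition}

A finite period means that the slab closes up to a loop of length $P$.

The proof uses a smoothing operator. Choose a function $\kappa$ of $e$ with $|\nabla\kappa|\le C|\nabla e|$, equal to $1$ on $U$ and supported where the retraction of $e$ is an oriented orthonormal frame. Then retract $e$. Write $f\approx f'$ if $\|f-f'\|\le C\delta$. Call a section $f$ of $L_\xi$ \emph{admissible} if it is supported in the support of $\kappa$, if $|f|^2\le C(\varpi+\varpi_0)$, and if $(1-\kappa)f\approx0$. For bounded $\omega\ge2$ put
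\[
\cR=(D^2+\omega^2)^{-1},\qquad \sR f=\kappa\Pi\cR f,\qquad \sR_af=-\kappa\Pi(e_a\cdot D\cR f),
\]
where $\Pi$ is the orthogonal projection onto $L_\xi$. These operators are bounded on $L^2$.

\begin{lemma}\label{lem:smooth}
If $f$ is admissible, then $\sR f$ and $\sR_af$ are admissible and bounded by $C\sqrt\varpi$, and $\nabla_a\sR f\approx\sR_af$. If also $\|\nabla_af-f_a\|+\|f\nabla e\|\le\lambda$ for all $a$, with admissible $f_a$, then $\|\sR_af-\sR f_a\|\le C(\lambda+\delta)$.
\end{lemma}

\begin{proof}
Let $\psi_s=e^{-sD^2}f$. Since $R\ge0$ and $|D\psi|^2\le n|\nabla\psi|^2$, the function $s|D\psi_s|^2+\frac n2|\psi_s|^2$ is a subsolution of the heat equation. Hence it is at most $\frac n2e^{-s\Delta}|f|^2$. As $e^{-s\Delta}\varpi\le e^s\varpi$, integration against $e^{-\omega^2s}$ shows that $\psi=\cR f$ satisfies
\[
|\psi|^2+|D\psi|^2\le C\varpi .
\]
Testing the equation for $\psi$ with $(1-\kappa)^2\psi$ gives $(1-\kappa)\psi\approx0$ and $(1-\kappa)\nabla\psi\approx0$.

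Put $\eta_a=e_a\cdot\psi-\psi\gamma_a=e_a\cdot\cR f-\cR(e_a\cdot f)$. In the quadratic form of $\nabla^*\nabla+R/4+\omega^2$, only derivatives of $e_a$ contribute to this commutator. So
\begin{equation}\label{eq:comm}
\|\eta_a\|_{H^1}^2\le C\int|\nabla e|\,\big(|\psi||\nabla\eta_a|+|\nabla\psi||\eta_a|\big).
\end{equation}
Up to a term bounded by $C|\nabla e||\psi|$, the Clifford relation gives
\begin{equation}\label{eq:cliff}
2\nabla_a\psi=-e_a\cdot D\psi-(D\psi)\gamma_a-D\eta_a .
\end{equation}
Insert \eqref{eq:cliff} in \eqref{eq:comm} for $\kappa\nabla\psi$, and use $|\eta_a|\le C\sqrt\varpi$. For $Y=\sum\|\eta_a\|_{H^1}$ we obtain $Y^2\le C\delta(Y+\delta)$, so $Y\le C\delta$. Applying $\Pi$ to \eqref{eq:cliff} gives $\nabla_a\sR f\approx\sR_af$. By Schur's lemma, $\eta_a\approx0$ also implies $\cR f\approx\sR f$. For the last claim, note that $Df=\sum f_b\gamma_b$ up to $C\lambda$. Hence $D\cR f=\sum(\sR f_b)\gamma_b$ up to $C(\lambda+\delta)$.
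\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
Call $f$ \emph{tame} if $|f|\le C$ and $(|\nabla f|-C)_+\approx0$. By Lemma \ref{lem:smooth}, the operator $\sR$ takes admissible sections to tame ones.

\emph{Step 1: exponentially decaying sections.}
Put $q=r_0+2$ and $\omega^2=q^2-|\xi|^2$. For smooth $w$ supported in $[-1,0]$ let $k[w]=u\,w(t)z_\xi$. Differentiate $k[w]$ twice, and use that $\cR$ and $D\cR$ are bounded on $L^2$. This gives
\[
\sR k[(q^2-\partial_t^2)w]=k[w]+O(E)
\]
in $L^2$, and then by Lemma \ref{lem:smooth} in $H^1$. Fix $w$, positive on $(-1,0)$, with $\int e^{qt}w\,dt=1$. Put
\[
y=\sR^2k[(q^2-\partial_t^2)(q-\partial_t)w].
\]
The lemma gives $\nabla_a\sR^2f\approx\sR\sR_af$. Therefore
\begin{equation}\label{eq:exp}
\nabla y\approx(i\xi-qe^n)y+\beta,\qquad\beta=k[w]e^n+O(E)\ \text{ in }H^1,
\end{equation}
where $y$ and the components of $\beta$ are tame. By Lemma \ref{lem:poincare}(b), on the old slab
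\begin{equation}\label{eq:old}
y=e^{-qt}\Big(c+\int_{-1}^te^{q\tau}w\,d\tau\Big)z_\xi+O(E)
\end{equation}
for a constant $c$.

\emph{Step 2: the function $t'$.}
Let $\chi=1-u^2b(t)$, where the bump function $b$ is $1$ on $[-1,0]$ and supported in $[-1.1,0.1]$. Then $\chi k[w]=O(E)$. Let $F$ be a real linear combination of $G_0$-translates of the functions $|y|$. By \eqref{eq:exp} and the divergence theorem for $\chi^2F^2e_n$,
\begin{equation}\label{eq:hardy}
2q\|\chi F\|^2=-2\int F^2\chi\,b'(t)\,dm+O(E)\|\chi F\| .
\end{equation}
For $F=|y|$ this gives $|c|\le e^{-q}|c+1|+o(1)$, so $\frac12\le|c+1|\le2$. Put $y_\xi=y/(c+1)$ and $\beta_\xi=\beta/(c+1)$. For $F=|y_\xi|\circ g-|y_s|$ with $g\in G_0$, we have $F=O(E)$ on the part of the slab where $b'<0$. Hence \eqref{eq:hardy} gives $\chi F=O(E)$ on all of $N$.

Let $r^2$ be the $G_0$-average of $|y_s|^2$, and define $t'$ by $r=e^{-qt'}$. Define $P$ by $e^{-qP}=\lim|c/(c+1)|$, for $\xi=s$. By \eqref{eq:old}, on the old slab $t'$ is close to $t$ for $t\ge0$, and to $t+P$ for $t\le-1$. Apply the divergence theorem to $\chi^2H(t')e_n$, for $H$ vanishing near $+\infty$. It shows that the distribution of $t'$ under $\chi^2d\mathrm{vol}$ has limiting density at most $\vol T$, supported in $[0,P-1]$ and equal to $\vol T$ on $(0.1,P-1.1)$.

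This proves (b), with $f=1-\chi+\chi\varrho(t')$, where $\varrho$ falls from $1$ to $0$ on $[P+1,P+2]$.

\emph{Step 3: the cut-off.}
Let $\lambda_1,\dots,\lambda_{n-1}$ be a short basis of $\Lambda^*$, and put $\lambda_0=0$. Define
\[
\fd_\xi=\sum_{g\in G_0}\big((|y_\xi|^2-r^2)^2+|\beta_\xi|^2\big)\circ g,\qquad
\fd=\sum_j\fd_{s+\lambda_j}.
\]
Let $U'=\{\frac12<t'<L+\frac12,\ \fd<\eta\}$, with $\eta$ small depending on $L$. By \eqref{eq:exp} and \eqref{eq:old}, the set $U'$ meets $\{u\ge\frac12,\,b(t)\ne0\}$ in volume $O(E^2)$. Indeed, there either $w(t)$ is not small or $t'$ is out of range. So $\sqrt{\fd_\xi}$ and $\nabla\beta_\xi$ are $O(E)$ on $U'$. Also $\varpi\ge1/C$ on $U'$, so $\nabla e\approx0$ there.

Define $x'\colon U'\to T$ by letting $e^{i\lambda_j\cdot x'}$ be the phase of $y_{s+\lambda_j}\bar y_s$. Put $\phi'=(x',t')$. By \eqref{eq:exp}, its error $\alpha'$ satisfies $\alpha'\approx\alpha_1$, where $|\alpha_1|\le\eta_0$ and $\alpha_1=O(E)$ in $H^1(U')$.

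Apply Lemma \ref{lem:small} to a bump function of $\fd$ times a bump function of $t'$. By tameness its gradient is $O(E)$. We find that $\{\eta/4\le\fd\le\eta/2\}$ has volume at most $C\delta^2+o(E^2)$, over a slightly smaller interval. Let $u'$ be $\varrho(\fd)$ times a cut-off in $t'$, where now $\varrho$ falls from $1$ to $0$ on $[\eta/4,\eta/2]$. Then (S1)--(S3) hold with error $O(E)$, by Step 2. By tameness, all terms of (S2) except $u'|\alpha'|$ are at most $C\delta+o(E)$, and so is $E^*$. Lemma \ref{lem:small} gives the same bound for $u'(1-\varrho(\fd_\xi))$. So these statements also hold for $u'\varrho(\fd_\xi)$.

\emph{Step 4: removing the remaining error.}
Let $\vartheta$ be a component of $d\phi'$. Alternatively, let $\vartheta=\im(\nabla y_\xi/y_\xi)$ and use the cut-off $u'\varrho(\fd_\xi)$. The form $\vartheta$ is closed. Moreover $\vartheta\approx p+\vartheta_1$, where $p\in\R^n$ is constant and $\vartheta_1$ is bounded and $O(E)$ in $H^1$. Test the identity
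\[
\nabla_a\vartheta(e_b)-\nabla_b\vartheta(e_a)=\vartheta([e_a,e_b])
\]
against smooth functions of $\phi'$. It shows that the weak limit of $(\vartheta-p)/E$ has exterior derivative of $L^2$-norm at most $C\lim\delta/E$. By Hodge theory on the flat cylinder, on a smaller interval this limit is within $C\lim\delta/E$ of the sum of a constant and an exact form. Now Lemma \ref{lem:poincare}(d) and a diagonal argument give smooth functions $h$, with $Eh\to0$ uniformly, and constants $p'=p+O(E)$, such that
\[
\|\vartheta-E\,d(h\circ\phi')-p'\|_{m'}\le C\delta+o(E).
\]
This is uniform in $\xi$, because $\xi$ was allowed to vary along the sequence.

Subtract the corrections from $\phi'$ and from the phases of $\varrho(\fd_\xi)y_\xi/|y_\xi|$. Average the corrected $t'$ over $G_0$. This removes the $V$-component of its constant $p'$. A linear change $1+O(E)$ of $(x',t')$ and of the twisting data now gives (S2). Factors $e^{-ip'_nt'}$ remove the $e^n$-components for the sections, and Lemma \ref{lem:triple} gives (S4). The few $\xi$ which enter the ball of radius $r_0$ under the linear change are handled by multiplication with $e^{i\lambda\cdot x'}$, $\lambda\in\Lambda^*$.
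\end{proof}

\begin{remark}\label{rem:period}
Suppose that $P<\infty$. A second slab with the same limiting $\vol T$, on which the function in (b) does not tend to zero, has length at most $P+1$, by Lemma \ref{lem:poincare}(b). In particular $P\ge|I|-1$. By (a), two such slabs which overlap in positive limiting measure both have finite period or both have infinite period.
\end{remark}

\section{Persistence of caps}\label{sec:caps}

\subsection{The local system}
\begin{definition}
An \emph{$(\ell,K,\delta)$-cap} consists of a constant rescaling of the metric, a frame field with $\|\nabla e\|_{L^2(N)}\le\delta$, and a slab over $(-\ell,\ell)$ of error $K\delta$. We require $U$, $u$ and the twisting data to be $G$-invariant (with $s$ taken modulo $\Lambda^*$), and we require $t\circ\sigma=-t$ and $\vol T=1$. The \emph{depth} of the cap is $[\Lambda:\Lambda']$.
\end{definition}

The covering radius $\epsilon$ of $\Xi$ is at most $C[\Lambda:\Lambda']^{-1/(n-1)}$, by (G1). Fix an even bump function $b$ on $(-1,1)$. The \emph{overlap} of two caps is the cosine of the angle between their functions $u^2b(t)$ in $L^2(N)$. Call two caps \emph{equivalent} if their overlap is at least $\frac12$.

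\begin{theorem}\label{thm:cover}
There are $\ell_0,K_0,\delta_0,D_0$, depending only on $G$, such that the following holds for $(\ell_0,K_0,\delta_0)$-caps of depth at least $D_0$. Equivalence is an equivalence relation. The equivalence classes form a covering, with finite and possibly empty fibers, of the space of $G$-invariant psc-metrics on $N$. The lattices $\Lambda$ form a local system of $\Z[G]$-modules on this covering.
\end{theorem}

We deduce this from the next proposition, which is proved in Subsection \ref{sub:frames}.

\begin{proposition}\label{prop:frames}
Let $\eta>0$. If $\ell$ is large enough, the following holds for every $K$. Take a sequence of $(\ell,K,\delta)$-caps with $\delta,\epsilon\to0$. Suppose that $\epsilon=o(\delta^2)$, or that the period is finite. Then there are frame fields $e'$ with $\|\nabla e'\|\le\eta\delta$ and $\|e'-e\|_m=O(\delta)$.
\end{proposition}

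\begin{lemma}\label{lem:overlap}
Let $\ell$ be large, and take two sequences of equivalent caps with $\delta\to0$. Then their overlap and the ratio of their scales tend to $1$. Moreover $e'=e\circ A+o(1)$ on $\{|t|<1\}$, where $A\in O(V)$ commutes with $G$ and carries the second limiting lattice to the first.
\end{lemma}

\begin{proof}
The ratio $\rho$ of the scales is bounded above and below, by the bound on the overlap. By Lemma \ref{lem:poincare}(b), $e'$ is close to $e\circ A$ on the first slab, for a constant $A\in SO(n)$. Equivariance shows that $A$ commutes with $G$. So it preserves $V$ and, up to sign, the last basis vector. Matching gives $u'\to1$ and $t'\mp\rho t\to c$ on $\{|t|<1\}$, and $c=0$ by symmetry. The same holds with the caps exchanged. Both cross-sections have volume one, so $\rho\to1$. Hence the overlap tends to $1$.

We may assume that the sign is $+$, or else compose $A$ with the reflection of $\R$; only $A|_V$ will be used. By Lemma \ref{lem:poincare}(d), the characters of $x'$ converge to functions of modulus one on $T\times(-1,1)$ with constant logarithmic derivative. So $A$ carries the second dual lattice into the first. The covolumes are equal.
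\end{proof}

\begin{lemma}\label{lem:improve}
For large $\ell$ and $K\ge K(\ell)$ the following holds. If the caps in Proposition \ref{prop:frames} have period at least $3\ell$, then they are equivalent to $(\ell,K,\delta/2)$-caps of the same depth.
\end{lemma}

\begin{proof}
Retract $e'$ and multiply $u$ by a cut-off function of $|e'-e|$. The line bundles $L_\xi$ for the two frames are identified on the remaining support. So we have a slab for $e'$ of error $O(\delta)$. Extend it over $(1,3\ell-2)$ by Proposition \ref{prop:extend}. From $t=\ell+5$ extend backwards over $(-\ell-2,\ell+2)$, as Remark \ref{rem:period} permits. The resulting slab has error $E'\le C(\ell)\delta$, independently of $K$.

It matches the old slab, and therefore its own image under $\sigma$. Replace $t$ by $\frac12(t-t\circ\sigma)$, and $u$ by $u\cdot(u\circ\sigma)\cdot\varrho(t+t\circ\sigma)$ for a bump function $\varrho$.

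Regard $x$ as a map to the old torus, so that $dx=Fe^{-1}$ up to $CE'$, with $F\in GL(V)$ and $F\to1$. For $g\in G$, apply Lemma \ref{lem:poincare}(c) to the characters of $x\circ g-gx$. As in Lemma \ref{lem:triple} we get $|Fg-gF|\le CE'$. So $F$ may be replaced by its $G$-average, and the new lattice is invariant. Finally rescale by $1+o(1)$ to make $\vol T=1$. The frame field was retracted three times, so $\eta$ can be fixed before $\ell$.
\end{proof}

Fix such an $\ell$, a constant $K_0$ which works for $\ell$ and for $2\ell$, and put $\ell_0=2\ell$.

\begin{lemma}\label{lem:open}
A sequence of $(\ell_0,K_0,\delta)$-caps with $\delta,\epsilon\to0$ has infinite period.
\end{lemma}

\begin{proof}
In an orthonormal frame, $R=-2\sum_a\dv((\dv e_a)e_a)$ up to a term bounded by $C|\nabla e|^2$. So on any slab
\begin{equation}\label{eq:scal}
\Big|\int Rw(t)\,dm-2\int w'(t)\dv e_n\,dm\Big|\le CE^2\qquad(w\in C_c^\infty(I)).
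\end{equation}
For each member of the sequence, let $\delta'$ be the infimum of all numbers for which there is an equivalent $(\ell,K_0,\delta')$-cap of the same depth. These caps have comparable scales, and $R>0$. So \eqref{eq:scal} gives $0<\delta'\le\delta$. Choose such caps with parameter less than $2\delta'$.

If the original period is finite, then by Remark \ref{rem:period} the new one is finite and at least $4\ell-1$. Now Lemmas \ref{lem:improve} and \ref{lem:overlap} contradict the definition of $\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Take $\delta_0$ small, and $D_0$ so large that $\epsilon\le\delta_0^3$. Arguing by contradiction, we obtain the following from the three lemmas. Every cap is equivalent to one with parameter $\delta_0/2$ and with the ratios in (S3) close to $1$. Equivalent caps have overlap close to $1$, so equivalence is transitive. Their lattices are related by a unique isomorphism close to the mean of $e^{-1}e'$. These isomorphisms are equivariant and compatible with composition, since they lie in discrete sets.

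The scales of caps are bounded above by the volume of $N$. They are also locally bounded below. Otherwise, in the unscaled metrics, we have $\|\nabla e\|^2\le\delta_0^2\rho^{n-2}$ with $\rho\to0$, while $\det e=1$ on a set of volume at least $\rho^n/2$. The Sobolev inequality for functions with small support has a constant depending only on $n$. It shows that the parallel limit of $e$ has $\det e\ge\frac12$. Then the limiting metric is flat, a contradiction. By Rellich's theorem the functions $u^2b(t)$ lie in a compact subset of $L^2(N)\setminus\{0\}$. So there are finitely many classes.

If two metrics are close, the canonical isometry between their tangent bundles turns caps with parameter $\delta_0/2$ for either one into caps with parameter $\delta_0$ for the other. It changes overlaps only slightly and does not change the lattices. This gives the local trivializations.
\end{proof}

\subsection{Frames from harmonic spinors}\label{sub:frames}
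\begin{proof}[Proof of Proposition \ref{prop:frames}]
In this proof $C$ is independent of $\ell$ and $K$.

\emph{Step 1: a good slab.}
Apply Proposition \ref{prop:extend} with $L=15$ and with $t-k$ in place of $t$, for the integers $10\le k\le\ell-20$. The weights $\varpi$ have sum at most one. So for some $k$ we obtain a slab of error $E_1=C\delta/\sqrt\ell$. Shift its interval to $(-7,7)$, and replace its cut-off by that of Lemma \ref{lem:poincare}(e). From now on $u,t,m$ refer to this slab.

\emph{Step 2: the basic inequality.}
Let $\zeta\in V$ with $\zeta=O(\delta)$, and put $E_2=E_1+|\zeta|$. Suppose first that $\epsilon=o(\delta^2)$. Choose $\xi=\zeta+o(\delta^2)$ in $\Xi$ and put $z=z_\xi$. Let $\chi$ rise from $0$ to $1$ on $[3,4]$. For $c=(c_-,c_+)\in\Sigma\oplus\Sigma$ define
\[
f=\chi(-t)c_-+\chi(t)c_+,\qquad B=u^2e^n\otimes zf',\qquad\psi=D^{-1}\mathrm{cl}(B),
\]
where $\mathrm{cl}$ is Clifford contraction. Put $X=\|\nabla\psi-B\|$. Let $W$ be a subspace of dimension $\dim\Sigma$ on which $\int_{|t|<1}z^*\psi\,dm=0$. Put
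\[
Q_\zeta=-i\gamma_n\gamma(\zeta),\qquad h_\pm=\int(\chi\chi')(\pm t)\dv e_n\,dm .
\]
The operators $Q_\zeta$ are Hermitian and traceless, and $Q_\zeta Q_{\zeta'}+Q_{\zeta'}Q_\zeta=2\langle\zeta,\zeta'\rangle$. We claim that for $c,c'$ in the unit ball of $W$,
\begin{gather}
\tfrac12X^2\le\sum_\pm\pm\big(m_0\langle Q_\zeta c_\pm,c_\pm\rangle+h_\pm|c_\pm|^2\big)+CE_2^2,\label{eq:energy}\\
|\langle\gamma_nc_+,c_+'\rangle-\langle\gamma_nc_-,c_-'\rangle|\le C(X+X'+E_2),\label{eq:green}
\end{gather}
where $m_0\to1$ is a constant.

Put $\theta=\psi-zf$. Then $\nabla\theta$ is at most $C(X+E_2)$ on the slab. By Lemma \ref{lem:poincare}(e), $|\theta|$ is this close to a constant $\rho$. Truncating at height $2\rho$, we see from part (b) that $z^*\theta$ is within $C(X+E_2+\rho E_2)$ of a constant vector. Its mean over $\{|t|<1\}$ vanishes. Hence
\begin{equation}\label{eq:theta}
\|\theta\|_m\le C(X+E_2).
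\end{equation}
Now \eqref{eq:green} follows from $\langle D\psi,\psi'\rangle=\langle\psi,D\psi'\rangle$.

Consider the symmetric form
\[
\cN(B,B')=\operatorname{Re}\int\langle\mathrm{cl}(B),\mathrm{cl}(B')\rangle-\langle B,B'\rangle .
\]
It vanishes if $B$ and $B'$ are multiples of the same real $1$-form. The Lichnerowicz formula gives $\cN(\nabla\psi,\nabla\psi)\ge0$. Since $\mathrm{cl}(\nabla\psi-B)=0$,
\begin{equation}\label{eq:null}
X^2\le2\cN(\nabla\psi,B)-\cN(B,B)=2\operatorname{Re}\sum_{a<n}\int\langle e_a\cdot\nabla_a\psi,e_n\cdot zf'\rangle\,dm .
\end{equation}
Integration by parts bounds the contribution of $\theta$ by $CE_2\|\theta\|_m$. It remains to insert $zf$ for $\psi$.

Derivatives of $t$ and of $|z|$ contribute purely imaginary terms. By Lemma \ref{lem:triple}, the phase of $z$ contributes the terms with $Q_\zeta$, up to $CE_2^2$. The connection coefficients $\langle\nabla_ae_b,e_n\rangle$ contribute only through their trace, which gives $h_\pm$. By the Koszul formula the other coefficients are combinations of $\langle[e_b,e_c],e_a\rangle$ with $a,b,c<n$. Up to a quadratic term this equals
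\[
dx^a([e_b,e_c])=\nabla_b\alpha_{ac}-\nabla_c\alpha_{ab}.
\]
Its integral against a test function of $t$ is at most $CE_1^2$, by parts. This proves \eqref{eq:energy}.

\emph{Step 3: finite period.}
If the period is finite, we have only $\xi=o(1)$. We cancel the difference $\xi-\zeta$ by a closed form on the loop. Proposition \ref{prop:extend}, applied to the good slab, gives a slab $Z$ over $(1,P-2)$ of error $O(\delta)$, which matches the good slab at both ends. Identify the tori as in that proposition, and put
\[
\beta=(\xi-\zeta)\cdot dx_Z,\qquad \varphi=u_Z^2\,\chi(t_Z)\chi(P'-t_Z)\,z_Zc_+ .
\]
Here $t_Z$, the phase of $z_Z$ and $P'\to P$ are adjusted by constants. By matching we can arrange that, on the good slab, $\varphi=zf+O(\delta)$ for $t>0$, and that the same holds for $t<0$ with $c_-$ replaced by $e^{i\vartheta}c_+$, for a constant $\vartheta$.

Replace $B$ by $B+i\beta\otimes\varphi$ in the definitions of $\psi$ and $X$. Put $Y=X+\delta+|c_--e^{i\vartheta}c_+|$. Then \eqref{eq:theta} holds with an additional term $o(Y)$. Let $\hat\psi$ be the truncation of $\psi$ at height $10$. On $Z$, before the second transition, $\nabla(\psi-\varphi)=O(X+\delta)$. So Lemma \ref{lem:poincare}(b) gives
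\[
|c_--e^{i\vartheta}c_+|=O(X+\delta)+o(Y).
\]
Thus $Y=O(X+\delta)$ and $\hat\psi-\varphi=O(Y)$ on $Z$.

Since $\beta$ is closed, integration by parts gives $\cN(\nabla\psi',i\beta\varphi)=-\cN(i\beta\psi',\nabla\varphi)$ for every $\psi'$. In particular $\cN(\nabla\varphi,i\beta\varphi)=0$. We also have $\nabla\varphi=B+i\beta\varphi+O(Y)$ and $|\beta|\le o(1)(1+|\alpha_Z|)$. The set $\{\psi\ne\hat\psi\}$ has measure $O(Y^2)$ in $Z$. Therefore
\[
\cN(\nabla\psi,i\beta\varphi)=-\cN(iu_Z^2\beta(\hat\psi-\varphi),B)+o(Y^2).
\]
In place of \eqref{eq:null} we obtain
\[
X^2\le2\cN(\nabla\psi-iu_Z^2\beta\hat\psi,B)+o(Y^2).
\]
So Step 2 applies with $\nabla-i\beta$ in place of $\nabla$. For this connection $z$ has derivative $i\zeta z$, up to $CE_1$. The integral in Lemma \ref{lem:triple} is changed only by that of $(\xi-\zeta)\cdot(dx-dx_Z)$. This is $o(\delta^2)$, by Lemma \ref{lem:poincare}(c) for the characters of $x-x_Z$. Thus \eqref{eq:energy} and \eqref{eq:green} hold again. The extra term $i\beta\varphi$ contributes only $o(Y)$ to the derivatives of sesquilinear expressions in the spinors $\hat\psi$.

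\emph{Step 4: the mean curvature terms.}
We show that $|h_\pm|\le CE_1^2$. Formula \eqref{eq:scal} with $w=1-\chi(t)^2-\chi(-t)^2$ gives $h_+\le h_-+CE_1^2$.

Repeat Steps 2 and 3 for $\zeta=0$, with sources both in the good slab and in its image under $\sigma$. These two slabs overlap in measure at most $CE_1^2$, by matching. In Step 3 the spinor $\varphi$ now has a summand for each of the two arcs between them. We get $W\subset\Sigma^4$ of dimension $2\dim\Sigma$. Numbering the values from left to right, we have
\[
\tfrac12X^2\le h_+(|c_1|^2+|c_4|^2)-h_-(|c_2|^2+|c_3|^2)+CE_1^2 .
\]
In particular $X\to0$. By Lemma \ref{lem:poincare}(b) on the cap, $c_2=c_3$ on the limit of $W$, after adjusting a phase. By \eqref{eq:green}, the pairs $(c_1,c_4)$ then span an isotropic space, of dimension at most $\dim\Sigma$. So the limit of $W$ contains all vectors $(0,c,c,0)$, and it contains non-zero vectors $(c_1,0,0,c_4)$. Hence
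\[
h_-\le CE_1^2+o(|h_+|+|h_-|),\qquad -h_+\le CE_1^2+o(|h_+|+|h_-|).
\]
The three inequalities prove the claim. We return to a single slab and drop $h_\pm$ from \eqref{eq:energy}.

\emph{Step 5: end values.}
We look for an $n$-tuple $Y$ of vector fields with $\|\nabla Y\|+\|Y-e\|_m\le\eta\delta/C$. This suffices. Indeed, after truncation $Y=e+O(\delta)$ on the whole cap, by Lemma \ref{lem:poincare}(b). We can then smooth $Y$, average it over $G$ and retract it.

Suppose that no such $Y$ exists for arbitrarily large $\ell$. Choose a diagonal sequence with $\ell\to\infty$, along which all the estimates above hold. Put $\lambda=\delta\ell^{-1/4}$. Then $E_1=o(\lambda)$ and $\lambda=o(\delta)$.

Say that a tensor field $F$ on $N$ has \emph{end values} $(F_-,F_+)$ and \emph{defect} $\rho\ge E_1$ if
\[
\|F-F_0(t)\|_m+\|\nabla F-u^2e^n\otimes F_0'(t)\|_{L^2(N)}\le\rho .
\]
Here $F_0$ is a profile, bounded in $C^1$ and equal to $F_\pm$ for $\pm t\ge4$, and tensors on the slab are written in the frame. Smooth operations on bounded fields multiply defects by bounded factors. The profile can be changed at will between its end values, by adding $u^2$ times the difference. So it is enough to find $Y$ with end values $(1,1)$ and defect $o(\delta)$. Sesquilinear expressions in the truncated spinors $\psi$ have defect $C(X+E_2)$, and their end values are the same expressions in $c_\pm$.

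Choose a function $f_0\colon N\to[0,1]$ with end values $(0,1)$ and a fixed profile, whose defect $\varkappa$ is minimal up to a factor two. We have $\varkappa\le C$. If $F$ has defect $\rho$, and if $F$ is scalar or $F_+=0$, then
\begin{equation}\label{eq:ends}
|F_+-F_-|\le C\rho/\varkappa .
\end{equation}
To see this, make the profile a linear interpolation and divide by $|F_+-F_-|$. A suitable function of the result competes with $f_0$.

\emph{Step 6: the case $\varkappa=o(\delta)$.}
Take $\zeta=\lambda^2\nu$ for a unit vector $\nu\in V$. Then $X=O(\lambda)$. The limit $W_\nu$ of $W$ is maximal isotropic for the form in \eqref{eq:green}. On it, $\langle Q_\nu c_+,c_+\rangle\ge\langle Q_\nu c_-,c_-\rangle$.

The limits of right end values of bounded vector fields of defect $O(\lambda)$ form a $G_0$-invariant subspace of $\R^n$. Let $A\in V$ be a unit vector orthogonal to it. Then $\langle\gamma(A)c_+,c'_+\rangle=0$ on $W_\nu$. By maximality, $0\oplus Q_A$ preserves $W_\nu$. So does its square, whence $W_\nu=W_-\oplus W_+$, with summands of dimension $\frac12\dim\Sigma$. If $c\in W_+$ and $Q_Ac=\pm c$, then
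\[
0\le\langle Q_\nu c,c\rangle=\pm\langle\nu,A\rangle|c|^2 .
\]
For $\langle\nu,A\rangle>0$ it follows that $W_+$ is the positive eigenspace of $Q_A$. This determines $A$. So the vectors $A$ span at most a line, and by (G1) there are none.

As $V$ has no $G_0$-fixed vectors, our invariant subspace contains $V$. Taking a cross product, we get an $n$-tuple $Y^+$ of defect $O(\lambda)$ with right end value $1$. In the same way we get $Y^-$ with left end value $1$. Put $Y=f_0Y^++(1-f_0)Y^-$.

\emph{Step 7: the remaining case.}
Now $\lambda/\varkappa\to0$. Take $\zeta=\lambda\varkappa\nu$. By \eqref{eq:energy}, $X^2=O(\lambda\varkappa)$, where $X$ now denotes the supremum over the unit ball. Apply \eqref{eq:ends} to $|\psi|^2$. It shows that $W$ is a graph $c_-=A_\nu c_+$, with
\[
A_\nu^*A_\nu=1+O((X+\lambda)/\varkappa)=1+o(1).
\]
The Hermitian operator $Q_\zeta-A_\nu^*Q_\zeta A_\nu$ is at least $-C\lambda^2$, by \eqref{eq:energy}. Its trace is $O(\lambda(X+\lambda))$, and hence so is its norm. Using \eqref{eq:energy} again, we get $X=O(\lambda)$. Together with \eqref{eq:green}, this shows that $A_\nu$ is unitary and commutes with $\gamma_n$ and $\gamma(\nu)$, all up to $O(\lambda/\varkappa)$.

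Let $\Psi_\nu$ be the truncation of the map $c_+\mapsto\psi$. For $b\in\Hom(\Sigma,\Sigma)$ the field $\Psi_\nu b\Psi_\nu^*$ is untwisted. It has defect $O(\lambda)$ and end values $(A_\nu bA_\nu^*,b)$. By \eqref{eq:ends}, the left value is independent of $\nu$ up to $O(\lambda/\varkappa)$. Let $\nu$ run through a basis. By Schur's lemma, $A_\nu$ is scalar up to $O(\lambda/\varkappa)$.

So the vector parts of the fields $\Psi_\nu\gamma_a\Psi_\nu^*$ form a tuple $Y'$ with end values $(A,1)$, where $A=1+O(\lambda/\varkappa)$. The tuple $Y=Y'\circ(f_0+(1-f_0)A^{-1})$ has end values $(1,1)$ and defect $O(\lambda)$. This finishes the proof.
\end{proof}

\section{Metrics of positive scalar curvature with caps}\label{sec:examples}

From now on ``cap'' has the meaning of Theorem \ref{thm:cover}, and $T=V/\Lambda_0$. We assume in addition:
\begin{itemize}
\item[(G2)] $G$ acts on $T$ by affine maps with the given linear parts, and its non-trivial elements have fixed sets of codimension at least three in $T\times\R$.
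\item[(G3)] There is a $G_0$-invariant rational subspace $V_1\subset V$ such that $G_0$ acts faithfully on $V/V_1$. There is a $G$-invariant homomorphism $s_0\colon\Lambda_0\to\Z/2$. There are primitive vectors $v\in\Lambda_0\cap V_1$ with $s_0(v)=1$ for which $\Z[G]v$ has arbitrarily large index in $\Lambda_0$.
\end{itemize}
Fix such a $v$, with index at least $D_0$, and put $\Lambda_0'=\Z[G]v$. Let $\Gamma$ be the finite group of lifts of elements of $G$ to $V/\Lambda_0'$. Give $T$ the spin structure which differs from the translation invariant one by $s_0$. Let $G/G_0$ act on $S^1$ by a reflection.

Since the spin structure is invariant, the classes $w_1,w_2$ of the free part of $(T\times S^1)/G$ are pulled back from $H^*(G;\Z/2)$. For a linear action they come from the representation $\R^n$. Let $\mathcal B\to BO$ be the normal $2$-type with fundamental group $\Gamma$, with $\pi_2=0$, and with these classes. The free part has a $\mathcal B$-structure. Every $\mathcal B$-manifold has a $G$-cover with an invariant spin structure, and by a cap on the manifold we mean a cap on this cover.

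\subsection{Marked metrics}
A \emph{$k$-marking} of a psc-metric on a compact $\mathcal B$-manifold is a sequence of $k$ caps with equivariant isomorphisms $\Lambda\cong\Lambda_0$. We require that the inequalities defining the caps are strict, and that their frame fields have disjoint supports in the interior. The group $\Aut_G(\Lambda_0)\wr\mathfrak S_k$ acts on markings. We write $g\sim g'$ if two marked metrics are joined by a path, fixed near the boundary, along which all these data vary continuously.

Let $Z\times D^c$ be embedded in the interior, with $Z$ closed and $c\ge3$, and let $\partial F=Z$. A \emph{modification} replaces $Z\times D^c$ by $F\times S^{c-1}$, compatibly with $\mathcal B$-structures. Surgeries are examples.

The Gromov--Lawson construction carries psc-metrics through a modification. It works for compact families, inside an arbitrarily small neighborhood of $Z$, and its result is unique up to an isotopy supported there; see \cite{GL,EF}. Since $Z$ has capacity zero, we can first cut off $e$ and $u$ near $Z$, with an arbitrarily small increase of the errors. So modifications are well defined on $\sim$-classes of marked metrics. They commute with changes of marking, and disjoint modifications commute with each other.

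\begin{proposition}\label{prop:atom}
There is a closed $\mathcal B$-manifold $P$ with a $1$-marked psc-metric $h$, and a subgroup of finite index in $\Aut_G(\Lambda_0)$, with the following property. Suppose that the action on $T$ is linear. Let $\gamma$ be an element of infinite order in this subgroup which preserves $V_1$. Then there are two modifications of $P$ whose results $h',h''$ satisfy $h'\sim\gamma h''$, after a diffeomorphism of $\mathcal B$-manifolds.
\end{proposition}

\subsection{Construction of the metrics}
\begin{proof}[Proof of Proposition \ref{prop:atom}]
We first construct metrics for which the form
\[
\mathcal E(f)=\int4\tfrac{n-1}{n-2}|\nabla f|^2+Rf^2
\]
is positive. Let $T_1\subset T$ be the subtorus tangent to $V_1$. The manifold $T\times[0,1]$ fibers over $Y=T/T_1\times[0,1]$, which has dimension at least three. Scale the fibers by a small $\rho>0$.

Choose an interior point $y\in Y$ with free $G_0$-orbit, and remove small balls around this orbit. Make the metric cylindrical near the new boundary, by a change in a collar of width $w$ with $R\ge-C/w$. Functions vanishing on this boundary satisfy $\int_{\rm collar}f^2\le Cw^2\int|\nabla f|^2$. So for small $w$ the form $\mathcal E$ on the base is positive on such functions.

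Over the sphere around $gy$, collapse the circles in the direction $gv$. For this, multiply their length by a concave function of the distance to the sphere, which closes them up smoothly and equals $1$ beyond distance $C\rho$. The curvature added in this way is non-negative and of order $\rho^{-2}$. It contributes at least $(C\rho)^{-1}$ times the boundary integral of $f^2$ to $\mathcal E$, per unit fiber volume. The lowest eigenfunction is $T_1$-invariant. So as $\rho\to0$ the lowest eigenvalue converges to the positive eigenvalue on the base. Fix a small $\rho$.

Attach to both ends cylinders $T\times[1,L]$ with metrics $dt^2+q_t$. Here the $q_t$ are $G_0$-invariant flat metrics of constant volume, which end in a multiple of the given metric on $V$. Their scalar curvature is $-\frac14|\dot q_t|^2$. For large $L$ we can arrange $|\dot q_t|\le\eta/t$, with $\eta$ as small as we wish. By Hardy's inequality
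\[
\int_1^Lf^2t^{-2}\,dt\le4\int_1^Lf'^2\,dt+2f(1)^2,
\]
the form $\mathcal E$ stays positive. Attach product cylinders of length $L'$, and glue the result to its $\sigma$-translate. We obtain a closed $G$-manifold $X_v$. The $\mathcal B$-structure extends over the collapsed circles, since $v\in\Lambda_0'$ and $s_0(v)=1$.

Conformal change by the lowest eigenfunction gives an invariant psc-metric on $X_v$. As $L'\to\infty$ the eigenvalue tends to zero. Near a gluing torus the normalized eigenfunction then converges to a positive harmonic function on $T\times\R$, which is constant. So the psc-metric converges smoothly to the flat one there.

Next we make the action free. The points of a maximal isotropy type form a closed invariant submanifold of codimension at least three. The Gromov--Lawson bending, which is equivariant, turns a small tube around it into a cylindrical end. Double along this end. The isotropy type disappears and no new one arises. After finitely many steps we have a free $G$-manifold, which contains the complement of an arbitrarily small neighborhood of the singular set. Let $P$ be its quotient. It inherits a $\mathcal B$-structure through the folding maps.

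The flat frame, the flat coordinates and the sections $e^{i\xi\cdot x}$ define a cap on $P$. Indeed, we can cut off near the singular set and over a long interval in $t$, at arbitrarily small cost. The cover with group $\Lambda_0/\Lambda_0'$ supplies the twisting data. The whole construction can be carried out in compact families.

Now let $\gamma$ preserve the $\mathcal B$-structure and lie in the identity component of the centralizer of $G$ in $GL(V)$. These conditions define a subgroup of finite index. For generic $y$, the orbits of $y$ and $y'=\gamma y$ are disjoint. Collapsing along $v'=\gamma v$ at $y'$ gives a manifold $X_{v'}$. Collapsing at both points gives $X_{v,v'}$. It is a modification of $X_v$ along $T_1\times y'$, and of $X_{v'}$ along $T_1\times y$.

We claim that both modified metrics are isotopic to the one constructed directly on $X_{v,v'}$. By symmetry it suffices to treat the first. Perturb the base to have $R>0$ on a ball around $y'$. Because of the boundary condition at $y$, the form $\mathcal E$ stays positive on the complement of this ball. So any deformation with $R>0$ over the ball is allowed. The conformal factor may be taken constant near $T_1\times y'$: add a small multiple of the potential of this submanifold, take the minimum with a large constant, and smooth. Thus we may carry out the modification by deforming the ball to a torpedo, removing its tip and collapsing the circles. Now run the deformation of the base backwards, keeping a hole around $y'$. The form on the base stays positive on functions which vanish on the holes. For small $\rho$ this gives the required path. For large $L$ and $L'$ the cap is present throughout.

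Finally, $\gamma$ maps $X_v$ isometrically to the manifold $X_{v'}$ constructed from the image of the flat metric. A path from $\gamma$ to $1$ in the centralizer, of determinant one, deforms this flat metric and its frame back to the original ones. Along this path the marking changes by $\gamma$. Making the actions free along these paths proves the proposition.
\end{proof}

\section{Loops of psc-metrics}\label{sec:loops}

Let $M$ be any closed $n$-dimensional $\mathcal B$-manifold with a psc-metric $g_0$, such that $M\to\mathcal B$ is $2$-connected. Such manifolds are obtained from $S^n$ by surgeries on spheres of dimension at most one. Their fundamental group is $\Gamma$.

\begin{proposition}\label{prop:loops}
Let $\gamma_1,\dots,\gamma_r$ be elements of $\mathfrak S_k$. Alternatively, let $k=1$ and let them be as in Proposition \ref{prop:atom}. Then $g_0$ is concordant to a $k$-marked metric $g$ with $g\sim[\gamma_i,\gamma_j]g$ for all $i,j$.
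\end{proposition}

\begin{proof}
Let $K$ be the boundary of a regular neighborhood of a $2$-skeleton of $M$. After an isotopy, $g_0$ is a product on a collar $C=K\times[0,1]$; see \cite{Ga1,EF}. Write $1$ for this product metric, and denote concatenation of metrics on $C$ by juxtaposition.

Let $\cT$ be a sequence of modifications which leads from $C$ to $C$, relative to the boundary. Any marked or unmarked metric $x$ on $C$ can be pushed into either end, away from the modifications. Hence
\begin{equation}\label{eq:central}
\cT(x)\sim x\,\cT(1)\sim\cT(1)\,x .
\end{equation}

Let $P_k$ consist of $k$ marked copies of $P$ and $k$ unmarked copies with the opposite $\mathcal B$-structure. By surgeries on spheres of dimension at most one, turn $C\sqcup P_k$ into a manifold $Q$ which is $2$-connected over $\mathcal B$. It carries a marked metric $h_Q$, and it is bordant to $C$ relative to the boundary. By the usual handle cancellation (see the proof of the cobordism theorem in \cite{EF}), $C$ is obtained from $Q$ by surgeries on spheres of dimensions $2,\dots,n-3$. They turn $h_Q$ into a marked metric $a$ on $C$. The inverse surgeries also have codimension at least three, and they turn $a$ back into $h_Q$.

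For each $i$ there are two ways to modify $P_k$ into a common manifold $P'$, with results that differ by $\gamma_i$. For a permutation these are just diffeomorphisms. In the other case use Proposition \ref{prop:atom}. By general position, the surgeries defining $Q$ are disjoint from the modifications. They give two disjoint sets of surgeries on $C\sqcup P'$. Perform both sets, and then surgeries of codimension at least three leading to $C$. We obtain two sequences $\cT_i',\cT_i''$ from $C$ through $Q$ to $C$, with $\cT'_i(a)\sim\gamma_i\cT''_i(a)$.

Put $b_i'=\cT_i'(1)$ and $b_i''=\cT_i''(1)$. By \eqref{eq:central} these metrics commute with all others, and $ab_i'\sim\gamma_i\,ab_i''$. For $i\ne j$ it follows that
\[
\gamma_i\gamma_j\,ab_i''b_j''\sim ab_i'b_j'\sim\gamma_j\gamma_i\,ab_i''b_j''.
\]
So $x=ab_1'\cdots b_r'$ satisfies $x\sim[\gamma_i,\gamma_j]x$. Let $\bar x$ be the unmarked mirror image of $x$. Then $x\bar x$ is concordant to $1$ relative to the boundary \cite{Ga2}. Let $g$ be the result of inserting $x\bar x$ in $C$.
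\end{proof}

Before constructing the groups, we show how the theorems follow from the next lemma.

\begin{lemma}\label{lem:groups}
Conditions \textup{(G1)--(G3)} can be satisfied for every odd $n\ge5$. For $n=295$ they can be satisfied by a linear action for which $\R^n$ is a spin representation. For $n=193$ they can be satisfied by a linear action for which $\Aut_G(\Lambda_0)$ preserves $V_1$ and is the unit group of an order in an indefinite quaternion division algebra over $\Q$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:free}, \ref{thm:odd} and \ref{thm:conc}]
Take $g$ from Proposition \ref{prop:loops}. By Theorem \ref{thm:cover}, the group $\pi_1(\Riem^+(M),g)$ permutes the finitely many classes of caps of $g$. The stabilizer of the set of marked classes has finite index. Its monodromy is a homomorphism to $\Aut_G(\Lambda_0)\wr\mathfrak S_k$, whose image contains all $[\gamma_i,\gamma_j]$.

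If the $\gamma_i$ run through $\mathfrak S_k$, the image in $\mathfrak S_k$ contains $A_k$. This proves Theorem \ref{thm:odd}.

For $n=193$, the group $\Aut_G(\Lambda_0)$ has a closed hyperbolic surface group as a subgroup of finite index. Choose $\gamma_1,\gamma_2,\gamma_3$ generating a free group of rank three. The image of the monodromy then contains a free group of rank two. Its intersection with the surface group is therefore a non-abelian free group or a hyperbolic surface group. Both map onto a free group of rank two. This proves Theorem \ref{thm:free}.

Finally, count the classes of caps, and take the maximum over the finitely many $G$-covers and spin structures. This number is invariant under isotopies and diffeomorphisms. It is at least $k$ for the metric $g$. So it is unbounded on every concordance class, which proves Theorem \ref{thm:conc}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:groups}]
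For $n=5$ let $\Lambda_0=\Z[\zeta]$, where $\zeta$ is a primitive eighth root of unity. Put $G=\langle\zeta\rangle$ and $G_0=\langle i\rangle$. Let $V_1$ be spanned by $1$ and $i$, let $s_0$ be reduction modulo $1-\zeta$, and take $v=2k+i$.

For $n=2d+1\ge7$ let $\Lambda_0=\Z[i]^d$, with basis $\epsilon_j$, $j\in\Z/d$. Let $G_0$ be generated by the coordinate sign changes $r_j$ and the cyclic shift, and let $G=\langle G_0,i\rangle$. Let $r_j$ act on $T$ with translation part $\frac{1+i}2(\epsilon_j+\epsilon_{j+1})$, and let $i$ and the shift act linearly. These translations have order two, are fixed by the diagonal matrices in $G$, and have sum zero. So this defines an action. The $r_j$ are the only elements whose linear fixed space has codimension less than three, and they act freely. Let $s_0$ be the sum of all real and imaginary parts. Take $v=(2k+i)\epsilon_1$ and $V_1=(2k+i)\R^d$; the construction allows $V_1$ to depend on $v$. In both families $\Z[G]v\subset(2k+i)\Lambda_0$.

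In the last two examples $V=V_1\oplus\sigma V_1$, where the summands are faithful, rationally irreducible and non-isomorphic $G_0$-modules. Each has at least two faithful real constituents, so (G1) and (G2) hold. For (G3) it suffices that a lattice in $V_1$ has a trivial composition factor modulo $2$, and is reducible modulo infinitely many primes $p$. Indeed, a sublattice $\Lambda_1$ then has an invariant surjection $s_0$ onto $\Z/2$. Put $\Lambda_0=\Lambda_1\oplus\sigma\Lambda_1$. By the Chinese remainder theorem there is a primitive $v\in\Lambda_1$ with $s_0(v)=1$ which lies in a proper submodule modulo $p$.

The group $H=SL_2(\mathbb F_8)$ is simple with trivial Schur multiplier. It has four real characters of degree $7$, one rational and three conjugate over a cubic field \cite{Atlas}. They give irreducible rational representations $U_7$ and $U_{21}$. Put $G=H\wr\Z/2$ and $V_1=U_{21}\otimes U_7$, so that $n=295$. Non-trivial self-dual simple modules in characteristic two have even dimension. As $\dim V_1=147$, there is a trivial composition factor. Reducibility holds at almost all primes which split in the cubic field. In degrees at most two, $H^*(G;\Z/2)$ is detected on $\langle\sigma\rangle$. On $\R^n$ the involution $\sigma$ has the eigenvalue $-1$ with multiplicity $148\equiv0$ modulo $4$. Hence the representation is spin.

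Finally, let $H$ be the product of the quaternion group and the dicyclic group of order $12$. Let it act on the quaternions from the left and the right. Its rational span is
\[
(-1,-1)_\Q\otimes(-1,-3)_\Q\cong M_2(A),\qquad A=(-1,3)_\Q .
\]
The algebra $A$ is an indefinite division algebra. Let $U_8$ be the simple $M_2(A)$-module.

Let $H_2$ be the $2$-group generated by the sign changes of $\Q^4$ and the Klein four-group of permutations. It acts absolutely irreducibly. Let $H$ act on $\Q^4$ through its quotient $\mathfrak S_3$, which normalizes $H_2$. Let $\mathfrak S_4$ act on $\Q^3$ by the rotations of the cube. Define $G_0$ as the image of $(H_2\rtimes H)\times\mathfrak S_4$ on
\[
U=U_8\otimes\Q^4\otimes\Q^3 .
\]
This module is irreducible of dimension $96$, with commutant $A$. Let $\varepsilon$ be the sign character of $\mathfrak S_4$. Let $G_0$ act on $V=(U\oplus U)\otimes\R$ by $(g,\varepsilon(g)g)$, and let $\sigma$ exchange the summands. It normalizes $G_0$, because $-1\in\ker\varepsilon$. The summands are not isomorphic, because a quarter turn has non-zero trace. So the commutant of $G$ is $A$, and it preserves the first summand $V_1$. We have $n=193$.

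The group $H_2\rtimes H$ is an extension of $\mathfrak S_3$ by a $2$-group, and an element of order three has fixed vectors in $U_8\otimes\Q^4$. So this module has a trivial composition factor modulo $2$. The same is true of $\Z^3$, and hence of $U$. Reducibility modulo $p$ holds for almost all $p$, since $A$ splits at almost all primes.
\end{proof}

\end{document}
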